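\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\mn}{\mathsf{n}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mz}{\mathsf{z}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\w}{\mathbf{w}}

\begin{document}

\title[A short proof of uniform subconvexity for $\GL(2)\times\GL(2)$]
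{A short proof of uniform subconvexity for\\
$\GL(2)\times\GL(2)$ $L$-functions in the spectral aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short proof of Xu's bound for the second moment of
$L(\frac12,f\times g)$ over a short spectral window, uniform in the spectral
parameter of $g$. The proof removes the $L^4$-norm of $g$ from the bound, and so
gives a Burgess-type bound for all Maass newforms of square-free level.
It consists of Bessel's inequality for the Rankin--Selberg period and two
elementary mean value estimates. No trace formula, shifted convolution sum or
triple product formula is used.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subconvexity problem asks for a power saving over the bound for a central
$L$-value that comes from the functional equation. We study it for the
Rankin--Selberg $L$-function of two Maass forms $f$ and $g$ whose spectral
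parameters $t_f$ and $t_g$ may both grow.

For fixed $g$, the first result is due to Sarnak \cite{Sar01}, in the weight
aspect. Blomer \cite{Blo05} treated arbitrary level and nebentypus, and the Weyl
exponent $2/3$ was reached by Lau--Liu--Ye \cite{LLY06} and Jutila--Motohashi
\cite{JM06}. Michel--Venkatesh \cite{MV10} proved subconvexity in all aspects of
$f$; see Hu--Michel--Nelson \cite{HMN} and Humphries--Yang \cite{HY26} for later
developments. For triple products, the Weyl bound of Blomer--Jana--Nelson
\cite{BJN23} improved on the work of Bernstein--Reznikov \cite{BR10}.

For varying $g$, Xu \cite{Xu25} bounded a short second moment in terms of the
$L^4$-norm of $g$. That proof passes through the Kuznetsov and Voronoi formulas,
uniform asymptotics for Bessel and hypergeometric functions, the spectral
decomposition of shifted convolution sums, the spectral large sieve and the
Watson--Ichino formula. We prove a stronger estimate with none of these tools.

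Let $\chi$ and $\psi$ be Dirichlet characters modulo $D$ and $q$. We write
$\mathcal{B}^*(D,\chi)$ for the $L^2$-normalised Maass newforms of weight zero,
level $D$ and nebentypus $\chi$, and we take spectral parameters in
$[0,\infty)\cup i(0,\frac12)$. Given $g\in\mathcal{B}^*(q,\psi)$ and $T\geq1$, put
$T_0=|T+t_g|$ and $L=|T-t_g|$.

\begin{theorem}\label{thm:main}
Let $q$ be square-free and $0<H\leq T/2$. Then
\begin{align}\label{eqn:main}
  \sum_{\substack{f\in\mathcal{B}^*(D,\chi)\\ T-H\leq t_f\leq T+H}}
  \left|L\left(\frac12,f\times g\right)\right|^2
  \ll_{q,D,\eps} T_0^{1+\eps}(1+L)^{\frac12}+T_0^{\eps}TH.
\end{align}
\end{theorem}

This contains both parts of the main theorem of \cite{Xu25}. There $\psi$ is also
required to be real and primitive.

\begin{corollary}[{\cite[Theorem 1.1]{Xu25}}]\label{cor:Xu}
Let $q$ be square-free and $T$ large. Suppose that
$T_0\ll(TH)^{\frac34-\eps}$ and $H\ll\min\{T^{1-\eps},L/\log T\}$.
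Then the left side of \eqref{eqn:main} is
\begin{align}\label{eqn:Xu1}
  \ll T_0^{1+\eps}L^{\frac12}\|g\|_4^2+T^{1+\eps}H.
\end{align}
If in addition $t_g\ll T^{1+\eps}/H$, then it is
\begin{align}\label{eqn:Xu2}
  \ll T^{\frac32+\eps}+T^{1+\eps}H.
\end{align}
\end{corollary}

Keeping a single term in \eqref{eqn:main} gives the following bound.

\begin{corollary}\label{cor:subconvex}
Let $q$ be square-free, $g\in\mathcal{B}^*(q,\psi)$, and
$f\in\mathcal{B}^*(D,\chi)$ with $t_f\geq1$. Then
\begin{align}\label{eqn:subconvex}
  L\left(\frac12,f\times g\right)\ll
  |t_f+t_g|^{\frac12+\eps}(1+|t_f-t_g|)^{\frac14}
  \ll|t_f+t_g|^{\frac34+\eps}.
\end{align}
\end{corollary}

In \cite{Xu25} the exponent $3/4$ is obtained when one of the forms is dihedral
or has level one, by means of the $L^4$-norm bounds of Humphries--Khan \cite{HK20}
and Ki \cite{Ki}.

\begin{remark}
For $D=q=1$, a recent preprint of Wang \cite{Wang26} states the bound
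$T^{1+\eps}H$ in the range $T^{1/3+\eps}\ll H\ll LT^{-\eps}$, $L\leq T$. This is
stronger than \eqref{eqn:main} when $H$ is smaller than $L^{1/2}$. The argument
there uses the Kuznetsov and Voronoi formulas, the spectral decomposition of
\cite{BJN24} and a weighted Motohashi formula, and it does not cover general level
and nebentypus. We make no use of it.

The first bound in \eqref{eqn:subconvex} is subconvex as soon as $|t_f-t_g|$
exceeds a fixed positive power of $|t_f+t_g|$. For level one, subconvexity in this
range with an unspecified exponent is due to Ye, building on \cite{HMN}; see the
account in \cite[\S1]{Wang26}.
\end{remark}

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

Put $X=T_0$ and $V=L^{1/2}$. It is enough to treat the window
$|t_f^2-T^2|\leq XV$. Let $f_u$ and $g_v$ be vectors in the representations of
$\SL_2(\R)$ generated by $f$ and $g$, and let $E$ be an Eisenstein series at the
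central point. The period $\int f_ug_vE$ is $L(\frac12,f\times g)$ times a triple
integral with an elementary kernel. We take the three vectors to be bump functions
with linear phases, of widths $X^{-1/2}$, $X^{-1/2}$ and $V^{-1}$. The triple
integral then has no oscillation, and its size is $(XV)^{-1/2}$. Only $u$ depends
on $f$, so Bessel's inequality gives
\begin{align*}
  \sum_f\left|L\left(\frac12,f\times g\right)\right|^2
  \ll X^{1+\eps}V\int|g_v|^2|E|^2.
\end{align*}
This holds for a two-parameter family of translates of $v$. We average over the
family and apply the Cauchy--Schwarz inequality. Two estimates finish the proof.

First, apart from a term that accounts for the cusps, $\|E\|_4\ll X^\eps$. Indeed
$E$ is built from exponential sums over the slopes of lattice vectors, and
distinct slopes are well spaced (\S\ref{subsec:slopes} and \S\ref{sec:E}).

Second, the average of $|g_v|^2$ has $L^2$-norm $O(X^\eps)$. The Fourier expansion
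limits the concentration of $|g_v|^2$ on small balls, and a Jacobian computation
turns this into the required bound (\S\ref{subsec:average} and \S\ref{sec:g}).

The ingredients have the following origins. Bessel's inequality together with the
explicit trilinear kernel is the method of Bernstein--Reznikov \cite{BR04,BR10},
and the integral of $|g_v|^2|E|^2$ is also the starting point of \cite{MV10}. The
use of localised vectors, and of the subgroups that nearly fix them, follows the
orbit method of Nelson--Venkatesh \cite{NV21}. Lemma \ref{lem:slopes} is a discrete
form of the $L^4$ argument of Fefferman \cite{Fef70}, H\"ormander \cite{Hor73} and
Zygmund \cite{Zyg74}. Lemma \ref{lem:average} is a transversality argument of the
kind used by C\'ordoba \cite{Cor77} and Ledrappier--Lindenstrauss \cite{LL03}. That
the fourth moment of the Hecke eigenvalues is enough arithmetic input for an
estimate of $L^4$ type was discovered by Ki \cite{Ki}, although we use neither his
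theorem nor his analysis of Bessel functions.

\medskip
\noindent\textbf{Notation.}
The letter $\eps$ denotes a small positive number which may change from line to
line. Implied constants may depend on $\eps$, $q$, $D$ and on fixed weight
functions. We write $e(x)=e^{2\pi ix}$ and
$\hat v(y)=\int_\R v(\xi)e(-y\xi)\,d\xi$, and $|\cdot|$ is the Euclidean norm of a
vector or a matrix.

\section{Background}\label{sec:background}

\subsection{Automorphic forms and $L$-functions}

A newform $f\in\mathcal{B}^*(D,\chi)$ has an expansion
\begin{align*}
  f(x+iy)=\rho_f\sum_{n\neq0}\lambda_f(n)\sqrt y\,K_{it_f}(2\pi|n|y)e(nx),
\end{align*}
where $\lambda_f(n)$ is the Hecke eigenvalue for $n\geq1$, and
$\lambda_f(-n)=\epsilon_f\lambda_f(n)$ with $\epsilon_f=\pm1$. By Kim--Sarnak
\cite{Kim03} and Iwaniec \cite{Iwa90} (see also \cite[\S2]{HM06}),
\begin{align}\label{eqn:standard}
  |\lambda_f(n)|\leq d(|n|)|n|^{\frac7{64}},\qquad
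  \Im t_f\leq\tfrac7{64},\qquad
  |\rho_f|^2\gg\cosh(\pi t_f)(1+|t_f|)^{-\eps}.
\end{align}
Put $M=qD$, regard $\chi\psi$ as a character modulo $M$, and let
\begin{align*}
  \mathcal{L}_f(s)=L(2s,\chi\psi)\sum_{n\geq1}\frac{\lambda_f(n)\lambda_g(n)}{n^s}.
\end{align*}
The Euler factors of $\mathcal{L}_f(s)$ and $L(s,f\times g)$ agree at $p\nmid M$.
At $p\mid M$ each is a product of at most four factors $(1-cp^{-s})^{-1}$ with
$|c|\leq p^{7/32}$. Hence (cf.\ \cite[p.~117]{Blo05})
\begin{align}\label{eqn:bad primes}
  L(\tfrac12,f\times g)\ll|\mathcal{L}_f(\tfrac12)|.
\end{align}

The next bound is well known; for level one see \cite[Lemma 3.6]{GRS13}.

\begin{lemma}\label{lem:hecke}
We have $\sum_{n\geq1}|\lambda_g(n)|^4n^{-1-\eps}\ll(1+|t_g|)^\eps$.
\end{lemma}

\begin{proof}
If $g$ is dihedral, then $|\lambda_g(n)|\leq d(n)$. Otherwise its adjoint lift
$\Pi$ is a cuspidal representation of $\GL(3)$ by \cite{GJ78}, and
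$|\lambda_g(p)|^2=1+\lambda_\Pi(p)$ for $p\nmid q$. Li's bound at the edge of the
critical strip \cite[Theorem 2]{Li10} gives
$L(1+\eps,\Pi\times\tilde\Pi)\ll(1+|t_g|)^\eps$. By \eqref{eqn:standard},
$\sum_p\sum_{j\geq2}|\lambda_g(p^j)|^4p^{-j}\ll1$. As
$\log L(s,\Pi\times\tilde\Pi)$ has non-negative coefficients, our sum is
\begin{align*}
  \ll\exp\Big(\sum_{p\nmid q}\frac{2+2|\lambda_\Pi(p)|^2}{p^{1+\eps}}\Big)
  \ll L(1+\eps,\Pi\times\tilde\Pi)^2,
\end{align*}
and the lemma follows.
\end{proof}

\subsection{The principal series}

Let $G=\SL_2(\R)$, $K=\mathrm{SO}(2)$, and
\begin{align*}
  \mn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
  \mn^-(\theta)=\begin{pmatrix}1&0\\\theta&1\end{pmatrix},\qquad
  \ma(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\end{align*}
Up to constants, Haar measure is $y^{-2}dx\,dy\,dk$ in the coordinates
$\mn(x)\ma(y)k$, and $y^{-2}dx\,dy\,d\theta$ in the coordinates
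$\mn(x)\ma(y)\mn^-(\theta)$. Norms of automorphic functions on $G$ are taken on
$\Y=\Gamma(M)\backslash G$, where $\Gamma(M)$ is the principal congruence subgroup.

We recall some standard facts (see \cite[Chapter 2]{Bump97} and \cite[\S2]{BH08}).
For a spectral parameter $t$, let $\mathcal{V}_t$ be the space of smooth even
functions on $\R^2\setminus\{0\}$ that are homogeneous of degree $-1-2it$. The
group $G$ acts on it by right translation. Writing $v(\xi)$ for $v(1,\xi)$, we have
$C_c^\infty(\R)\subset\mathcal{V}_t$ and
\begin{align}\label{eqn:action}
  (hv)(\xi)=|a+c\xi|^{-1-2it}\,v\left(\frac{b+d\xi}{a+c\xi}\right),
  \qquad h=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\end{align}
The Whittaker function of $v$ and the $G$-invariant norm are
\begin{align*}
  W_v(y)=|y|^{\frac12-it}\hat v(y)\quad(y\neq0),\qquad
  \|v\|^2=\int_\R|W_v(y)|^2\frac{dy}{|y|},
\end{align*}
where in general $\hat v$ is an improper integral. The generators of $\mn(x)$ and
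$\ma(y)$ act on $W_v$ by $2\pi iy$ and $y\frac{d}{dy}$.

The representation generated by $f$ is a copy of $\mathcal{V}_{t_f}$. More
precisely, to $v\in\mathcal{V}_{t_f}$ corresponds a rapidly decaying function $f_v$
with $f_v(hh')=f_{h'v}(h)$, with $f_v(\gamma h)=\chi(d)f_v(h)$ for
$\gamma\in\Gamma_0(D)$ of bottom row $(c,d)$, and with
\begin{align}\label{eqn:Fourier}
  f_v(\mn(x)\ma(y))=\sum_{n\neq0}\frac{\lambda_f(n)}{|n|^{1/2}}W_v(ny)e(nx).
\end{align}
Distinct newforms generate orthogonal spaces, and $\|f_v\|_2/\|v\|$ does not depend
on $v$. The $K$-fixed vector $(1+\xi^2)^{-1/2-it_f}$ corresponds to
$2\pi^{1/2+it_f}f/(\rho_f\Gamma(\frac12+it_f))$. So for real $t_f$,
\eqref{eqn:standard} gives
\begin{align}\label{eqn:norm}
  \|f_v\|_2\ll(1+t_f)^\eps\|v\|.
\end{align}
We define $g_v$ for $v\in\mathcal{V}_{t_g}$ in the same way.

\subsection{The cusps}

Let $\mathfrak{S}=\{\mn(x)\ma(y)k:0\leq x\leq1,\ y\geq\frac1{2q},\ k\in K\}$. For
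$Q\mid q$, let $\sigma_Q\in G$ be an Atkin--Lehner matrix, scaled to have
determinant one. Since $q$ is square-free, the points $\sigma_Q\infty$ represent
all cusps of $\Gamma_0(q)$, and the sets $\sigma_Q\mathfrak{S}$ cover
$\Gamma_0(q)\backslash G$. By Atkin--Lehner theory
(\cite{AL78}, \cite[Appendix A]{KMV02}),
\begin{align}\label{eqn:cusps}
  g_v(\sigma_Q\mn(x)\ma(y)k)=\sum_{n\neq0}\frac{c_Q(n)}{|n|^{1/2}}W_{kv}(ny)e(nx),
  \qquad|c_Q(n)|=|\lambda_g(n)|.
\end{align}
We use the hypothesis on $q$ nowhere else.

The height of $h\in G$ is
$\hgt(h)=\max_{\p\in\Z^2\setminus\{0\}}|\p h|^{-2}$. It is $\gg1$ everywhere, and
$\ll y$ on $\sigma_Q\mathfrak{S}$. The lattice $\Z^2h$ has
$O(\rho^2+\rho\hgt(h)^{1/2})$ non-zero vectors of length at most $\rho$, and none
if $\rho<\hgt(h)^{-1/2}$. Summing dyadically,
\begin{align}\label{eqn:lattice}
  \sum_{\p\in\Z^2\setminus\{0\}}\min\{|\p h|^{-1-\eps},|\p h|^{-3}\}
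  \ll\hgt(h)^{\frac12+\eps}.
\end{align}

Let $X\geq\max\{1,|t_g|\}$. We call $v\in\mathcal{V}_{t_g}$ \emph{$X$-bounded} if
$\|v\|\ll1$, $\|Y_1v\|\ll X$ and $\|Y_1Y_2v\|\ll X^2$ for all $Y_1$, $Y_2$ in a
fixed basis of the Lie algebra of $G$. In that case $hv$ is $|h|^2X$-bounded.

\begin{lemma}\label{lem:bounded}
If $v$ is $X$-bounded, then for all $k\in K$,
\begin{align}\label{eqn:tail}
  \int_\R\left(1+\frac{y^2}{X^2}\right)|W_{kv}(y)|^2\frac{dy}{|y|}\ll1.
\end{align}
Moreover $\|g_v\|_\infty\ll X^{3/2}$ and
$\int_\Y|g_v(h)|^2\hgt(h)^{1+\eps}dh\ll X^{2\eps}$.
\end{lemma}

\begin{proof}
Let $W=W_{kv}$. In $L^2(dy/|y|)$, the functions $W$, $yW$ and $y\frac{d}{dy}(yW)$
have norms $O(1)$, $O(X)$ and $O(X^2)$. This gives \eqref{eqn:tail}. Integrating
the derivative of $|yW|^2$, it also gives $|yW(y)|^2\ll X^3$. The sup-norm bound
then follows from \eqref{eqn:cusps} and \eqref{eqn:standard}. By \eqref{eqn:cusps}
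and Parseval's identity in $x$, the last integral is
\begin{align*}
  \ll\sum_{n\geq1}\frac{|\lambda_g(n)|^2}{n^{1+\eps}}
  \int_K\int_\R|W_{kv}(y)|^2|y|^\eps\frac{dy}{|y|}\,dk,
\end{align*}
which is $O(X^{2\eps})$ by Lemma \ref{lem:hecke} and \eqref{eqn:tail}.
\end{proof}

\section{Analytic preliminaries}\label{sec:prelim}

\subsection{An exponential sum over slopes}\label{subsec:slopes}

The slope of $\p=(p_1,p_2)$ is $\theta(\p)=p_1/p_2$. We call a smooth function
$A(\theta,\rho)$ \emph{admissible} if it is supported in $\frac18\leq\rho\leq4$ and
$\partial_\theta^i\partial_\rho^jA\ll_{i,j,B}(1+|\theta|)^{-B}$ for all $i,j,B$. We
write $A[\p]=A(\theta(\p),p_2)$, and note that $A[\p]\ll(1+|\p|)^{-3}$.

\begin{lemma}\label{lem:slopes}
Let $A$ be admissible, $V\geq1$ and $1\leq R\ll V^{1/2}$. Let $\alpha$ be a
function on $(\Z/M\Z)^2$ with $|\alpha|\leq1$, and put
\begin{align*}
  \Theta(h)=\sum_{\p\in\Z^2\ \mathrm{primitive}}\alpha(\p)\,
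  e^{iV\theta(\p h)}A[\p h/R].
\end{align*}
Then $\|\Theta\|_4^4\ll R^4\log2R$.
\end{lemma}

\begin{proof}
Right multiplication by $\mn^-(j)$ adds $j$ to the slope and fixes the second
coordinate. By a partition of unity in $\theta$ and the invariance of
$\|\cdot\|_4$, we may therefore assume that $A$ is supported in $|\theta|\leq1$.
Let $\omega$ be a smooth probability density supported in $|x|\leq c_0$,
$1\leq y\leq2$, where $c_0$ is a small constant. By invariance again, it suffices
to show that for each $h$,
\begin{align}\label{eqn:local L4}
  \iint\omega(x,y)\,|\Theta(h\mn(x)\ma(y))|^4\,dx\,dy\ll R^4\log2R.
\end{align}

The matrix $\mn(x)\ma(y)$ sends a vector with slope $\theta$ and second coordinate
$p_2$ to one with slope $y\theta/(1+x\theta)$ and second coordinate
$y^{-1/2}(1+x\theta)p_2$. So the primitive vectors of $\Z^2h$ that contribute to
\eqref{eqn:local L4} have $|\theta|\leq2$ and $0<p_2\asymp R$. The determinant of
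two distinct such vectors is a non-zero integer, so their slopes differ by
$\gg R^{-2}$.

Expand the fourth power. Four vectors with slopes $\theta_1,\dots,\theta_4$
contribute an integral $\iint\Omega(x,y)e^{iVy\Psi(x)}dx\,dy$. Here $\Omega$ is
supported in the support of $\omega$ and has bounded derivatives, and
\begin{align*}
  \Psi(x)=\frac{\theta_1}{1+x\theta_1}+\frac{\theta_2}{1+x\theta_2}
  -\frac{\theta_3}{1+x\theta_3}-\frac{\theta_4}{1+x\theta_4}.
\end{align*}
Put $S_1=\theta_1+\theta_2-\theta_3-\theta_4$,
$S_2=\theta_1\theta_2-\theta_3\theta_4$ and $S=|S_1|+|S_2|$. The first two terms of
$\Psi$ add up to $(e_1+2xe_2)/(1+xe_1+x^2e_2)$, where $e_1=\theta_1+\theta_2$ and
$e_2=\theta_1\theta_2$, and similarly for the last two. By the mean value theorem
in $(e_1,e_2)$, we have $\Psi^{(j)}\ll_jS$ for all $j\geq0$. On the other hand
\begin{align*}
  \Psi(0)=S_1,\qquad\Psi'(0)=2S_2-(\theta_1+\theta_2+\theta_3+\theta_4)S_1,
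\end{align*}
so $|\Psi|+|\Psi'|\gg S$ on $|x|\leq c_0$ if $c_0$ is small enough. Thus the
gradient of $y\Psi(x)$ is $\gg S$, and all its derivatives are $O(S)$. Integration
by parts bounds the integral by $(1+VS)^{-3}\ll(1+R^2S)^{-3}$.

It remains to count the quadruples with $S\leq JR^{-2}$, for $J\geq1$. They satisfy
\begin{align*}
  (\theta_1-\theta_3)(\theta_2-\theta_3)=S_2-\theta_3S_1\ll JR^{-2}.
\end{align*}
There are $O(R^2)$ choices for $\theta_3$. The integers
$m_i=\lfloor R^2|\theta_i-\theta_3|\rfloor\ll R^2$ satisfy $m_1m_2\ll JR^2$, which
leaves $O(JR^2\log2R)$ choices for $(\theta_1,\theta_2)$. Then
$|S_1|\leq JR^{-2}$ leaves $O(J)$ choices for $\theta_4$. The count is therefore
$O(J^2R^4\log2R)$. Multiplying by $J^{-3}$ and summing over $J=1,2,4,\dots$ proves
\eqref{eqn:local L4}.
\end{proof}

\subsection{An averaging operator}\label{subsec:average}

For $0\leq\tau\leq1$, put
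\begin{align}\label{eqn:z}
  Z=\begin{pmatrix}\tau&0\\1&-\tau\end{pmatrix},\qquad
  \mz(r)=\exp(rZ)=\cosh(\tau r)I+\frac{\sinh(\tau r)}{\tau}Z,
\end{align}
where the quotient means $r$ if $\tau=0$. For $0<U\ll1$, the ball
$B_U=\{b\in G:|b-I|\leq U\}$ has volume $\asymp U^3$. For a function $F$ on $\Y$,
define
\begin{align*}
  \mathcal{P}F(h)=\int_0^1\!\!\int_0^1F(h\mn(x)\mz(r))\,dx\,dr,\qquad
  \mathcal{A}_UF(h)=U^{-3}\int_{B_U}F(hb)\,db.
\end{align*}

\begin{lemma}\label{lem:average}
There is an absolute constant $C\geq1$ such that, uniformly in $\tau$, every
non-negative $F\in L^2(\Y)$ satisfies
\begin{align*}
  \|\mathcal{P}F\|_2^2\ll\sum_{U=1,\frac12,\frac14,\dots}U\,\|\mathcal{A}_{CU}F\|_2^2.
\end{align*}
\end{lemma}

\begin{proof}
Put $\mathcal{C}(b)=\int_\Y F(hb)F(h)\,dh\geq0$. Expanding the square gives
\begin{align}\label{eqn:square}
  \|\mathcal{P}F\|_2^2\leq
  \iiint_{[-1,1]^3}\mathcal{C}(\mz(r_1)\mn(x)\mz(r_2))\,dr_1\,dx\,dr_2.
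\end{align}
We change variables to $b=\mz(r_1)\mn(x)\mz(r_2)$. Let
\begin{align*}
  Z_x=\mn(x)Z\mn(-x)=\begin{pmatrix}\tau+x&-2\tau x-x^2\\1&-\tau-x\end{pmatrix}.
\end{align*}
Since Haar measure is bi-invariant, the Jacobian is a constant multiple of the
determinant of the three traceless matrices $Z$,
$\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, $Z_x$. Hence $db$ is a
constant multiple of $|x|\,dr_1\,dx\,dr_2$.

The map is injective on each of the regions $x>0$ and $x<0$. Indeed, $b$ determines
$|x|$, because $\tr(ZbZb^{-1})=\tr(ZZ_x)=2\tau^2-x^2$. Two preimages with the same
$x$ lead to $\exp((r_1-r_1')Z)=\exp((r_2'-r_2)Z_x)$. As $I$, $Z$, $Z_x$ are
linearly independent, \eqref{eqn:z} forces $r_1=r_1'$ and $r_2=r_2'$.

Suppose that $U/2<|x|\leq U$. Then $b=\mz(r_1+r_2)\cdot\mz(-r_2)\mn(x)\mz(r_2)$
lies in one of the $O(1/U)$ sets $b_0B_{C_1U}$, where $b_0=\mz(jU)$ with $j\in\Z$,
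$|j|\leq2/U$, and $C_1$ is absolute. So this range contributes
$\ll U^{-2}\max_{b_0}\int_{b_0B_{C_1U}}\mathcal{C}(b)\,db$ to \eqref{eqn:square}.
As $b_0$ is bounded, there is an absolute $C\geq1$ such that
$b_0B_{C_1U}\subset b_1^{-1}b_0B_{CU}$ for all $b_1\in B_U$. Averaging over $b_1$,
we get
\begin{align*}
  \int_{b_0B_{C_1U}}\mathcal{C}(b)\,db
  &\ll U^{-3}\int_{B_U}\int_{B_{CU}}\mathcal{C}(b_1^{-1}b_0b_2)\,db_2\,db_1\\
  &\ll U^3\int_\Y\mathcal{A}_{CU}F(hb_0)\,\mathcal{A}_{CU}F(h)\,dh
  \leq U^3\|\mathcal{A}_{CU}F\|_2^2.
\end{align*}
Summing over $U$ completes the proof.
\end{proof}

\section{Reduction of Theorem \ref{thm:main}}\label{sec:reduction}

Write $t_g=t+i\nu$, so that $t,\nu\geq0$ and $\nu=0$ unless $g$ is exceptional. Put
\begin{align*}
  X=T+t\asymp T_0,\qquad\tau=\frac tX,\qquad\ell_f=\frac{t_f^2-t^2}{X}.
\end{align*}
The intervals $I_V^\pm=\pm[(V-1)^2,V^2]$ with $V=1,2,\dots$ tile the real line. Fix
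a sign and $V\leq3X^{1/2}$, and let $\mathcal{F}$ be the set of
$f\in\mathcal{B}^*(D,\chi)$ with $T/2\leq t_f\leq2T$ and $\ell_f\in I_V^\pm$. We
shall prove that
\begin{align}\label{eqn:goal}
  \sum_{f\in\mathcal{F}}\left|L\left(\frac12,f\times g\right)\right|^2\ll X^{1+\eps}V.
\end{align}

This implies Theorem \ref{thm:main}. Indeed, for $|t_f-T|\leq H$ the numbers
$\ell_f$ lie in an interval $\mathcal{I}\subset[-X,4X]$ which has length $4TH/X$
and contains $T-t$. The tile $I_V^\pm$ has length $2V-1\geq V$. Among the tiles
that meet $\mathcal{I}$, at most two are not contained in it, and these have length
$\ll(1+L+|\mathcal{I}|)^{1/2}$. Hence the sum of $V$ over the tiles that meet
$\mathcal{I}$ is $\ll TH/X+(1+L)^{1/2}$, and \eqref{eqn:main} follows.

\subsection{The test vectors}

Let $\delta$ be a small absolute constant, to be chosen in Lemma \ref{lem:period}.
Fix a smooth $\beta\geq0$ supported in $[-\delta,\delta]$ with $\int\beta=1$, and
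define $v_0\in\mathcal{V}_{t_g}$ by
\begin{align*}
  v_0(\xi)=X^{\frac14-\nu}\beta(X^{\frac12}\xi)e^{-iX\xi}.
\end{align*}
By \eqref{eqn:action}, the Lie algebra acts through $\partial_\xi$,
$\xi\partial_\xi+\frac12+it_g$ and $\xi^2\partial_\xi+(1+2it_g)\xi$. Each of these
sends a function of the shape of $v_0$ to $X$ times another, with $\beta$ staying
in a bounded subset of $C_c^\infty(\R)$. Such functions have norm $O(1)$, since
their Fourier transforms are $\ll X^{-1/4-\nu}(1+X^{-1/2}|2\pi y+X|)^{-2}$. Thus
$v_0$ is $X$-bounded.

Let $\alpha(c,d)=\chi\psi(d)$ if $M\mid c$, and $\alpha(c,d)=0$ otherwise. For
$\Re s>1$, define
\begin{align}\label{eqn:E}
  E(h,s)=\sum_{\substack{\p\in\Z^2\\(\p h)_2>0}}\alpha(\p)\,
  \beta(\theta(\p h))\,e^{\pm iV\theta(\p h)}\,(\p h)_2^{-2s}.
\end{align}
This is an Eisenstein series for $\Gamma_0(M)$ with nebentypus
$\overline{\chi\psi}$. It continues meromorphically in $s$, with moderate growth in
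$h$, and it is regular at $s=\frac12$; see \S\ref{sec:E}. We write
$E(h)=E(h,\frac12)$.

\subsection{The period}

\begin{lemma}\label{lem:period}
Let $\delta$ be small enough. Let $0\leq x,r\leq1$ and $v=\mn(x)\mz(r)v_0$. For
each $f\in\mathcal{F}$ there is $u\in\mathcal{V}_{t_f}$ with $\|u\|\ll1$ and
\begin{align*}
  \left|\int_\Y f_u(h)g_v(h)E(h\ma(V))\,dh\right|
  \gg(XV)^{-\frac12}\left|L\left(\frac12,f\times g\right)\right|.
\end{align*}
\end{lemma}

\begin{proof}
Until $\delta$ is chosen, implied constants are independent of it. We first
describe $v$. The first column of $\mz(r)$ has entries $a=e^{\tau r}$ and
$c=\sinh(\tau r)/\tau$, which satisfy $2\tau ac+1=a^2$. By \eqref{eqn:action},
$v(-x+\eta)$ is supported in $\eta\ll\delta X^{-1/2}$, and there its argument is
\begin{align*}
  -2t\log(a+c\eta)-\frac{X\eta}{a(a+c\eta)}.
\end{align*}
The derivative of this at $\eta=0$ is $-X(2\tau ac+1)/a^2=-X$, and the second
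derivative is $O(X)$. Hence
\begin{align}\label{eqn:v}
  \arg v(-x+\eta)=\mathrm{const}-X\eta+O(\delta),\qquad
  \int_\R|v(\xi)|\,d\xi\asymp X^{-\frac14-\nu}.
\end{align}
Put $\Delta=(t_f+t)/X\in[\frac12,2]$, and define $u$ by
\begin{align}\label{eqn:u}
  u(\Delta-x+\eta)=X^{\frac14}\beta(X^{\frac12}\eta)e^{iX\eta}.
\end{align}

Next we compute $P(s)=\int_\Y f_u(h)g_v(h)E(h\ma(V),s)\,dh$ for large $\Re s$.
Passing to primitive $\p$ in \eqref{eqn:E} extracts the factor $L(2s,\chi\psi)$,
and leaves a sum over the bottom rows of $\Gamma_0(M)$. We unfold this sum and
insert \eqref{eqn:Fourier}. With $v_\theta=\mn^-(\theta)v$,
$u_\theta=\mn^-(\theta)u$ and $(-1)^j=\epsilon_f\epsilon_g$, $j\in\{0,1\}$, the
result is
\begin{align*}
  P(s)=c_M\epsilon_fV^s\mathcal{L}_f(s)\int_\R\beta(V\theta)e^{\pm iV^2\theta}
  \int_\R\sgn(y)^j|y|^{\mu-1}\hat v_\theta(y)\hat u_\theta(-y)\,dy\,d\theta,
\end{align*}
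where $\mu=s-i(t_f+t_g)$ and $c_M>0$ depends only on $M$. For $|\theta|\leq\delta$,
the functions $v_\theta$ and $u_\theta$ have compact supports, the first lying to
the left of the second. As distributions on $\xi>0$,
\begin{align*}
  \int_\R\sgn(y)^j|y|^{\mu-1}e(y\xi)\,dy=\gamma(\mu)\xi^{-\mu},\qquad
  \gamma(\mu)=i^j\pi^{\frac12-\mu}
  \frac{\Gamma(\frac{\mu+j}2)}{\Gamma(\frac{1-\mu+j}2)}.
\end{align*}
So the $y$-integral is
$\gamma(\mu)\iint v_\theta(\xi_1)u_\theta(\xi_2)(\xi_2-\xi_1)^{-\mu}d\xi_1d\xi_2$.
We substitute $\xi_i\mapsto\xi_i/(1-\theta\xi_i)$. The resulting triple integral is
entire in $s$, and analytic continuation gives
\begin{align}\label{eqn:period}
  P(\tfrac12)=c_M\epsilon_fV^{\frac12}\mathcal{L}_f(\tfrac12)\,
  \gamma\big(\tfrac12-i(t_f+t_g)\big)\,\mathcal{J},
\end{align}
where
\begin{align*}
  \mathcal{J}=\iiint
  \frac{v(\xi_1)u(\xi_2)\beta(V\theta)e^{\pm iV^2\theta}}
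  {(\xi_2-\xi_1)^{\frac12+i(t_f+t_g)}}
  \left(\frac{1-\theta\xi_2}{1-\theta\xi_1}\right)^{i(t_f-t_g)}
  \frac{d\xi_1\,d\xi_2\,d\theta}{\sqrt{(1-\theta\xi_1)(1-\theta\xi_2)}}.
\end{align*}

On the support of the integrand, $\xi_1=-x+\eta_1$ and $\xi_2=\Delta-x+\eta_2$ with
$\eta_i\ll\delta X^{-1/2}$, and $|\theta|\leq\delta/V$. Recall that
$t_f+t=X\Delta$, that $t_f-t=\ell_f/\Delta\ll V^2$, and that $V\ll X^{1/2}$. By
Taylor's theorem and $|\ell_f\mp V^2|\leq2V$,
\begin{align*}
  -(t_f+t)\log(\xi_2-\xi_1)&=\mathrm{const}+X\eta_1-X\eta_2+O(\delta),\\
  (t_f-t)\log\frac{1-\theta\xi_2}{1-\theta\xi_1}
  &=-\ell_f\theta+O(\delta)=\mp V^2\theta+O(\delta).
\end{align*}
These linear terms cancel those of \eqref{eqn:v}, \eqref{eqn:u} and
$e^{\pm iV^2\theta}$. So the argument of the integrand is constant up to
$O(\delta)$. We choose $\delta$ to make this error at most $1$. Since $\xi_2-\xi_1$
and $1-\theta\xi_i$ are $\asymp1$, we obtain
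\begin{align*}
  |\mathcal{J}|\gg\int_\R|v(\xi)|\,d\xi\int_\R|u(\xi)|\,d\xi
  \int_\R\beta(V\theta)\,d\theta\asymp X^{-\frac12-\nu}V^{-1}.
\end{align*}
The gamma factor in \eqref{eqn:period} has modulus $1$ if $\nu=0$, and modulus
$\asymp X^\nu$ in general, by Stirling's formula. The lemma now follows from
\eqref{eqn:bad primes}.
\end{proof}

The functions $\overline{f_u}$, one for each $f\in\mathcal{F}$, are orthogonal and
have norm $O(X^\eps)$ by \eqref{eqn:norm}. We apply Bessel's inequality to
$g_v(h)E(h\ma(V))$, which does not depend on $f$, and then integrate over $x$ and
$r$. As $g_v(h)=g_{v_0}(h\mn(x)\mz(r))$, this yields
\begin{align*}
  \sum_{f\in\mathcal{F}}\left|L\left(\frac12,f\times g\right)\right|^2
  \ll X^{1+\eps}V\int_\Y\Phi(h)\,|E(h\ma(V))|^2\,dh,
  \qquad\Phi=\mathcal{P}(|g_{v_0}|^2).
\end{align*}
Thus \eqref{eqn:goal} is reduced to
\begin{align}\label{eqn:regoal}
  \int_\Y\Phi(h)\,|E(h\ma(V))|^2\,dh\ll X^\eps.
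\end{align}

\section{The contribution of the Eisenstein series}\label{sec:E}

\begin{lemma}\label{lem:E}
We have $E(h)=E^\flat(h)+O(V^\eps\hgt(h)^{\frac12+\eps})$, where $E^\flat$ is a
function on $\Y$ with $\|E^\flat\|_4\ll V^\eps$.
\end{lemma}

\begin{proof}
We only use that $\alpha$ has period $M$ and is bounded by $1$. After complex
conjugation we may take the plus sign in \eqref{eqn:E}. Fix a smooth $\kappa$
supported in $[1,2]$ with $\int\kappa=1$, and put
\begin{align*}
  \phi(\p)=e^{iV\theta(\p)}\beta(\theta(\p))\kappa(p_2),\qquad
  \phi^*(\w)=V\int_{\R^2}\phi(\p)e^{iV(p_2w_1-p_1w_2)}\,d\p.
\end{align*}
For $\Re s>1$ we have
\begin{align}\label{eqn:theta}
  E(h,s)\int_0^\infty\kappa(\rho)\rho^{2s-1}d\rho
  =\int_0^\infty\sum_{\p\in\Z^2}\alpha(\p)\phi(\p h/R)\,\frac{dR}{R^{1+2s}}.
\end{align}
Let $R_0^2=MV/2\pi$. The form $p_2w_1-p_1w_2$ is $G$-invariant, so Poisson
summation gives
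\begin{align*}
  \sum_{\p\in\Z^2}\alpha(\p)\phi(\p h/R)
  =\frac{R^2}{V}\sum_{\p\in\Z^2}\alpha^*(\p)\,\phi^*(R\,\p h/R_0^2),
\end{align*}
where $\alpha^*$ is the finite Fourier transform of $\alpha$, again of period $M$
and bounded by $1$. We insert this in \eqref{eqn:theta} for $R\geq R_0$, and
replace $R$ by $R_0^2/R$ there. The term $\p=0$ contributes
$\alpha^*(0)\phi^*(0)V^{-1}R_0^{2-2s}/(2s-2)$. The remaining terms are entire in
$s$ and of moderate growth in $h$. This gives the continuation of $E(h,s)$, and
\begin{align}\label{eqn:Poisson}
  E(h)=\int_0^{R_0}\sum_{\p\neq0}
  \Big(\alpha(\p)\phi(\p h/R)+\frac{M}{2\pi}\alpha^*(\p)\phi^*(\p h/R)\Big)
  \frac{dR}{R^2}+O(|\phi^*(0)|).
\end{align}

We claim that $\phi^*$ has the same shape as $\phi$, up to a small error:
\begin{align}\label{eqn:dual}
  \phi^*(\w)=e^{iV\theta(\w)}A^*[\w]+O\big(V^{-1}(1+|\w|)^{-3}\big)
\end{align}
with $A^*$ admissible. Put $\kappa_1(\rho)=\rho\kappa(\rho)$ and
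$\beta_1(\zeta)=\hat\beta(\zeta/2\pi)$. Writing $\p=(\rho\theta,\rho)$, we find
\begin{align*}
  \phi^*(\w)=V\int_1^2\kappa_1(\rho)\,\beta_1\big(V(\rho w_2-1)\big)\,
  e^{iV\rho w_1}\,d\rho.
\end{align*}
Let $\varpi$ be smooth, supported in $[\frac18,4]$ and equal to $1$ on
$[\frac14,2]$. If $w_2\notin[\frac14,2]$, then $|\rho w_2-1|\gg1+|w_2|$. So by the
rapid decay of $\beta_1$ and integration by parts in $\rho$, the function
$(1-\varpi(w_2))\phi^*(\w)$ goes into the error term of \eqref{eqn:dual}. The
substitution $\zeta=V(\rho w_2-1)$ shows that
$\varpi(w_2)\phi^*(\w)=e^{iV\theta(\w)}A^*[\w]$, where
\begin{align*}
  A^*(\theta,w_2)=\frac{\varpi(w_2)}{w_2}\int_\R
  \kappa_1\left(\frac{1+\zeta/V}{w_2}\right)\beta_1(\zeta)\,e^{i\zeta\theta}\,d\zeta.
\end{align*}
This and its $w_2$-derivatives are Fourier transforms of Schwartz functions of
$\zeta$, uniformly in $V\geq1$. So $A^*$ is admissible, as claimed.

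The error term of \eqref{eqn:dual}, together with $\phi^*(0)$, contributes to
\eqref{eqn:Poisson}
\begin{align*}
  \ll1+V^{-1}\sum_{\p\neq0}\min\{|\p h|^{-1},R_0^2|\p h|^{-3}\}
  \ll\hgt(h)^{\frac12+\eps},
\end{align*}
by \eqref{eqn:lattice}. Two terms of the same form remain, with amplitudes
$A=\beta(\theta)\kappa(\rho)$ and $A=A^*$. We treat them together, writing $\alpha$
for either set of coefficients. Replace $\p$ by $m\p$, with $m\geq1$ and $\p$
primitive, and replace $R$ by $mR$. Each term becomes a constant multiple of
\begin{align*}
  \int_0^{R_0}\sum_{\p\ \mathrm{primitive}}\alpha_R(\p)\,
  e^{iV\theta(\p h)}A[\p h/R]\,\frac{dR}{R^2},
  \qquad
  \alpha_R(\p)=\sum_{m\leq R_0/R}\frac{\alpha(m\p)}{m}\ll\Big(\frac{R_0}{R}\Big)^\eps.
\end{align*}
The range $R\leq1$ contributes
$\ll V^\eps\sum_{\p\neq0}\min\{|\p h|^{-1-\eps},|\p h|^{-3}\}$, and
\eqref{eqn:lattice} applies again. We define $E^\flat$ to be the total contribution
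of the range $1<R\leq R_0$. There the sum over $\p$ has $L^4$-norm $O(RV^\eps)$ by
Lemma \ref{lem:slopes}. Minkowski's inequality gives $\|E^\flat\|_4\ll V^\eps$.
\end{proof}

\section{The contribution of $g$}\label{sec:g}

\begin{lemma}\label{lem:balls}
If $v$ is $X$-bounded and $0<U\ll1$, then
$\|\mathcal{A}_U(|g_v|^2)\|_2^2\ll X^\eps U^{-1}$.
\end{lemma}

\begin{proof}
The ball $B_U$ is invariant under conjugation by $K$. Its elements have the form
$\mn(x_1)\ma(y_1)k_1$ with $|x_1|$, $|\log y_1|$, $|k_1-I|\leq C_2U$, for a
constant $C_2$. For a function $\varphi(x,y)$ of period $1$ in $x$, put
\begin{align*}
  \mathcal{M}\varphi(x,y)&=U^{-2}\iint_{|x_1|,\,|\log y_1|\leq C_2U}
  |\varphi(x+yx_1,yy_1)|^2\,\frac{dx_1\,dy_1}{y_1},\\
  \mathcal{N}(\varphi)&=\left(\int_{1/2q}^\infty\int_0^1
  \mathcal{M}\varphi(x,y)^2\,\frac{dx\,dy}{y}\right)^{\frac14}.
\end{align*}
We cover $\Gamma_0(q)\backslash G$ by the sets $\sigma_Q\mathfrak{S}$, use
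$y^{-2}\ll y^{-1}$ on $\mathfrak{S}$, and apply the Cauchy--Schwarz inequality to
the average over $k_1$. This reduces the lemma to the bound
$\mathcal{N}(\varphi)\ll X^\eps U^{-1/4}$ for the series $\varphi$ in
\eqref{eqn:cusps}, uniformly in $k$ and $Q$.

Now $\mathcal{N}$ is a seminorm, so we may split the series by the sign of $n$ and
into dyadic blocks. The two signs are treated alike. Let $\varphi_N$ be the part
with $N\leq n<2N$, and write $W=W_{kv}$. The $j$-th Fourier coefficient of
$|\varphi_N(\cdot,y)|^2$ vanishes for $|j|\geq N$. It is bounded by the zeroth
coefficient, and hence by $N^{-1}\sum_{N\leq n<2N}|\lambda_g(n)W(ny)|^2$. As
$y\gg1$, the average over $x_1$ multiplies it by $O((1+U|j|)^{-1})$. By Parseval's
identity,
\begin{align*}
  \int_0^1\mathcal{M}\varphi_N(x,y)^2\,dx\ll\min\{N,U^{-1}\}
  \left(\frac1{NU}\int_{Y\gg N}|W(Y)|^2\,\Lambda(y/Y)\,\frac{dY}{Y}\right)^2,
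\end{align*}
where we have put $Y=nyy_1$ and
\begin{align*}
  \Lambda(y)=\sum_{\substack{N\leq n<2N\\|\log(ny)|\leq C_2U}}|\lambda_g(n)|^2.
\end{align*}
This sum has $O(1+NU)$ terms. By the Cauchy--Schwarz inequality and
Lemma \ref{lem:hecke},
\begin{align*}
  \int_0^\infty\Lambda(y)^2\,\frac{dy}y
  \ll(1+NU)\,U\sum_{n<2N}|\lambda_g(n)|^4\ll(1+NU)\,NU\,(NX)^\eps.
\end{align*}
Minkowski's inequality in $Y$ and \eqref{eqn:tail} now give
\begin{align*}
  \mathcal{N}(\varphi_N)^4
  &\ll\min\{N,U^{-1}\}\left(1+\frac1{NU}\right)(NX)^\eps
  \left(\int_{Y\gg N}|W(Y)|^2\,\frac{dY}{Y}\right)^2\\
  &\ll U^{-1}(NX)^\eps\min\{1,X/N\}^4.
\end{align*}
We take fourth roots and sum over $N=1,2,4,\dots$.
\end{proof}

We can now prove \eqref{eqn:regoal}. Apply Lemma \ref{lem:average} to
$F=|g_{v_0}|^2$. By Lemma \ref{lem:balls} and the sup-norm bound in
Lemma \ref{lem:bounded},
\begin{align*}
  \|\Phi\|_2^2\ll\sum_{U=1,\frac12,\frac14,\dots}\min\{X^\eps,UX^6\}\ll X^{2\eps}.
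\end{align*}
By Lemma \ref{lem:E} and the Cauchy--Schwarz inequality, the left side of
\eqref{eqn:regoal} is
\begin{align*}
  \ll\|\Phi\|_2\,\|E^\flat\|_4^2
  +V^\eps\int_\Y\Phi(h\ma(1/V))\hgt(h)^{1+\eps}\,dh.
\end{align*}
The first term is $O(X^\eps)$. In the second, $\Phi(h\ma(1/V))$ is an average of
$|g_v(h)|^2$ over the vectors $v=\ma(1/V)\mn(x)\mz(r)v_0$, which are $XV$-bounded.
So this term is $O(X^\eps)$ by Lemma \ref{lem:bounded}. This proves
\eqref{eqn:regoal}, and with it Theorem \ref{thm:main}. \qed

\section{Proof of Corollaries \ref{cor:Xu} and \ref{cor:subconvex}}

Assume the hypotheses of Corollary \ref{cor:Xu}. For large $T$ we have $H\leq T/2$,
so Theorem \ref{thm:main} applies. From $T\leq T_0\ll(TH)^{3/4}$ we get
$H\gg T^{1/3}$ and $T_0\ll T^{3/2}$. In particular $L\gg1$, and $T_0^\eps$ may be
replaced by $T^\eps$. Since $\|g\|_2=1$ and $\Gamma_0(q)\backslash\mathbb{H}$ has
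finite volume, H\"older's inequality gives $\|g\|_4\gg1$. Hence \eqref{eqn:main}
implies \eqref{eqn:Xu1}. If also $t_g\ll T^{1+\eps}/H$, then $T_0$ and $L$ are
$O(T)$, and \eqref{eqn:main} implies \eqref{eqn:Xu2}.

For Corollary \ref{cor:subconvex}, take $T=t_f$ and $H=\frac12$ in
\eqref{eqn:main}, and note that $TH\leq T_0$. \qed

\end{document}
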